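# High temperature limits for the directed polymer with marginally heavy-tailed disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the directed polymer in dimension $d\ge3$ with weights $1+\beta\omega$, where $\omega$ has tail exponent $\alpha$. Small disorder is relevant for $\alpha\le\alpha_c=1+2/d$ and irrelevant above. Scaling limits are known for $\alpha<\alpha_c$. At $\alpha_c$, neither the intermediate disorder regime nor the order of the logarithm of the free energy has been identified. We show that a sharp transition occurs at $\log N\sim{\rm const.}\,\beta^{-\alpha_c/2}$, with an explicit constant. Below it the log-partition function has stable fluctuations, whose scale is given by a tangent function, and above it the partition function vanishes. We also obtain the exact logarithmic asymptotics of the free energy. The results hold in a window of exponents around $\alpha_c$, where they give a Kosterlitz–Thouless phase diagram and the asymptotics of the critical curve.

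## 1. Introduction

### 1.1. The model

Fix $d\ge3$. Let $(\omega_{n,x})_{n\ge1,x\in\mathbb Z^d}$ be i.i.d. with law $\mathbb P$. Let $S$ be a simple random walk from the origin, with law $\mathbf P$ and transition kernel $p_n(x)$. For $\beta\in(0,1)$ set
$$w_{n,x}=1+\beta\omega_{n,x},\qquad Z_N=\mathbf E\Big[\prod_{n=1}^Nw_{n,S_n}\Big].$$
We take $\omega\ge-1$ and centered, so $Z_N$ is a positive martingale. *Weak disorder* means that its limit is positive. The free energy is
$$F(\beta)=\lim_N\tfrac1N\mathbb E\log Z_N=\sup_N\tfrac1N\mathbb E\log Z_N\le0 .$$
The weights increase with $\beta$ in convex order. Hence $F$ is non-increasing, and weak disorder holds below a threshold $\beta_c$ and fails above it [CY06, V21].

For light tails, the behavior as $\beta\to0$ is well understood in the dimensions where $\beta_c=0$. The case $d=1$ is treated in [AKQ14]. In the marginal dimension $d=2$, Caravenna, Sun and Zygouras [CSZ17] found a sharp transition at $\log N\sim\pi\beta^{-2}$ and the limit law below it. Berger and Lacoin [BL17] proved that $\beta^2\log|F|\to-\pi$; see [BN26] for a refinement.

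Heavy tails change the picture. Dey and Zygouras [DZ16] identified the high temperature limits for $d=1$ and weights $e^{\beta\omega}$ with polynomial tails for $\omega$. For the present model with $\mathbb P(\omega>x)\asymp x^{-\alpha}$, Viveros [V21] showed that $\beta_c>0$ if and only if $\alpha>\alpha_c$, where
$$q:=2/d,\qquad \alpha_c:=1+q .$$
For $\alpha<\alpha_c$ he found the exponent of $F$, and Berger and Lacoin [BL21] found the intermediate disorder limit. Gomez [G26] extended the latter to a large class of systems, under a strict subcriticality condition that excludes $\alpha_c$.

At $\alpha=\alpha_c$ the best bounds we know are those of [V21], which builds on Lacoin's work on pinning [L16]. They say that $|F(\beta)|$ is at least of order $\exp(-c\beta^{-2\alpha_c})$ and is smaller than every power of $\beta$.

In this article we solve the marginal problem, proving the heavy-tailed counterparts of [CSZ17] and [BL17]. We let $\beta\to0$ along a sequence, and we allow $\mathbb P$ and $\alpha$ to vary along it. Our assumptions are the following.

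**(A)** $\omega\ge-1$ and $\mathbb E\omega=0$.

**(B)** For some $c_*>0$,
$$\lim_{x_0\to\infty}\limsup_{\beta\to0}\sup_{x\ge x_0}|x^\alpha\,\mathbb P(\omega>x)-c_*|=0.$$

**(C)** $(\alpha-\alpha_c)/(qh)\to\vartheta\in\mathbb R$, where
$$h:=\sqrt{(d+2)\kappa c_*}\;\beta^{\alpha_c/2},\qquad \kappa:=\frac{2^{q}d}{2\pi}\,\alpha_c^{-d/2}.$$

A fixed law with $\mathbb P(\omega>x)\sim c_*x^{-\alpha_c}$ satisfies (B) and (C) with $\vartheta=0$.

Let $(y,b)$ solve
$$y'=-b/2,\qquad b'=-yb,\qquad y(0)=\vartheta,\quad b(0)=1.\tag{1.1}$$
Since $y^2-b$ is constant, the lifetime $T(\vartheta)$ of the solution is infinite for $\vartheta\ge1$. For $\vartheta<1$,
$$T(\vartheta)=\int_{-\infty}^{\vartheta}\frac{2\,dy}{y^2+1-\vartheta^2},$$
which equals $2\arccos(-\vartheta)/\sqrt{1-\vartheta^2}$ when $|\vartheta|<1$. For $\vartheta=0$ we have $y(\tau)=-\tan(\tau/2)$ and $T=\pi$.

Let $\mathcal X$ be the $\alpha_c$-stable variable with
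$$\log E e^{it\mathcal X}=q\int_0^\infty(e^{itz}-1-itz)\,z^{-1-\alpha_c}dz .$$

**Theorem 1.1** ($\log N\sim\tau/h$). *Assume* (A)–(C) *and let $N=\lfloor e^{\tau/h}\rfloor$, with $0<\tau<\infty$.*

- *If $\tau<T(\vartheta)$, then*
$$h^{-1/\alpha_c}\log Z_N\xrightarrow{(d)}(\vartheta-y(\tau))^{1/\alpha_c}\,\mathcal X .$$
- *If $\tau>T(\vartheta)$, then $Z_N\to0$ in probability.*

*In particular, for a fixed law with exponent $\alpha_c$ the transition is at $\tau=\pi$, and the limit below it is $(\tan\frac\tau2)^{1/\alpha_c}\mathcal X$.*

The same constant governs the infinite system.

**Theorem 1.2** ($N=\infty$). *Under* (A)–(C), *$h\log|F(\beta)|\to-T(\vartheta)$. In particular, for a fixed law with exponent $\alpha_c$,*
$$\lim_{\beta\to0}\beta^{\alpha_c/2}\log|F(\beta)|=-\frac{\pi}{\sqrt{(d+2)\kappa c_*}} .$$

**Theorem 1.3** ($\alpha\downarrow\alpha_c$). *Under* (A)–(C) *with $\vartheta>1$, weak disorder holds for small $\beta$. Consequently, for a family of laws satisfying* (A), *and* (B) *with the limit $\alpha\downarrow\alpha_c$ in place of $\beta\to0$,*
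$$\beta_c(\alpha)^{\alpha_c}\sim\frac{d^2(\alpha-\alpha_c)^2}{4(d+2)\kappa c_*}.$$

An example of such a family is $\omega=(\alpha-1)Y-1$ with $P(Y>x)=(1+x)^{-\alpha}$.

### 1.2. Heuristics

This subsection is not used in the proofs. A path chosen under the size-biased measure meets weights larger than $x$ at a rate proportional to $x^{1-\alpha}\approx x^{-q}$. Joining two of them at time distance $n$ costs a factor of order $n^{-d/2}$. Since $(n^{-d/2})^q=1/n$, every scale of distances contributes equally.

Group the large weights into blocks whose internal gaps are at most $e^s$. Suppose that blocks of weight above $e^{(s+t)/q}$ occur at rate $\varepsilon e^{-s}e^{-(1+\theta)t}$ for $t\ge0$. Increasing $s$ shifts $t$, and it merges pairs of blocks. The convolution of two exponentials produces a factor $t$, so the form of the rate is preserved, with
$$d\varepsilon/ds=-\theta\varepsilon,\qquad d\theta/ds=-\kappa\varepsilon .$$
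After rescaling this is (1.1). It is the Kosterlitz–Thouless flow that describes the exponential solutions of the Derrida–Retaux equation [DR14, HMP20]. The power $-1/2$ of the disorder density that appears in $\log|F|$ was found for the hierarchical Derrida–Retaux model in [HS18].

The $(\vartheta,\tau)$ plane thus splits into two regions. In $\{\tau<T(\vartheta)\}$ blocks remain sparse and their effects add up to a stable law. In $\{\tau>T(\vartheta)\}$ they have coalesced. The boundary satisfies $T(\vartheta)\sim\pi\sqrt2\,(1-\vartheta)^{-1/2}$ as $\vartheta\uparrow1$, which is the Kosterlitz–Thouless essential singularity.

### 1.3. Strategy

The key idea comes from [DZ16]. There the disorder is cut at a level matched to the region that the walk explores. The bulk is treated by a multilinear expansion, and the energy of the excess is compared with its entropy cost through an increasing sequence of scales.

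At $\alpha_c$ a single cut is not enough, because groups of large weights act as new large weights. We therefore cut again on every scale. Blocks below the cutoff are absorbed into the kernel of the expansion, and blocks above it are merged. This gives an upper bound. For the lower bound, we join blocks in the true partition function at stopping times.

Both bounds lead to the following recursion, which we analyze in the Appendix.

**Lemma 1.4.** *Fix $\delta,\kappa',C,b_0>0$. Suppose that $\theta_0/h\to\vartheta$, that $2\kappa'\varepsilon_0/h^2\to b_0$, and that*
$$\theta_{j+1}=\theta_j-\kappa'\delta\varepsilon_j,\qquad \varepsilon_{j+1}=\varepsilon_je^{-\theta_j\delta}(1+e_j),\qquad |e_j|\le C\varepsilon_j\log(1/\beta).$$

(i) *If the solution of* (1.1) *with $b(0)=b_0$ exists on $[0,\tau]$, then $(\theta_j/h,\,2\kappa'\varepsilon_j/h^2)-(y,b)(j\delta h)\to0$ uniformly for $j\delta h\le\tau$.*

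(ii) *If $\vartheta>\sqrt{b_0}$, then for small $\beta$ we have $0<\theta_j\le\theta_0$ for all $j$. Hence $\sum_j\varepsilon_j\le\theta_0/(\kappa'\delta)$.*

Several further tools are borrowed. Averaging the environment off a size-biased path goes back to Birkner [B04]. The finite-volume criterion in Section 3 follows [CV06, JL25], and concatenation at stopping times is also used in [JL25]. The concentration argument in Section 5 is modeled on [CTT17]. For the link between size-biasing and infinite divisibility used in Section 4, see [AGK19].

### 1.4. The boundary $\tau=T(\vartheta)$

We prove nothing about the law of $Z_N$ on the boundary itself. Also, the essential singularity is obtained by letting $\beta\to0$ first and $\vartheta\uparrow1$ afterwards. We make no claim about the critical behavior at a fixed $\alpha>\alpha_c$.

### 1.5. Roadmap

Section 2 contains the truncation and Section 3 the lower bound. Theorem 1.1 is proved in Section 4, and Theorems 1.2 and 1.3 in Section 5.

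Limits are taken as $\beta\to0$ unless stated otherwise. Constants $C$ may depend on parameters fixed before this limit, while $C_d$ depends only on $d$. We write
$$a:=\frac{h^2}{2\kappa},\qquad \theta_0:=\frac{\alpha-\alpha_c}{q},\qquad \sigma:=h^{1/\alpha_c}\asymp\beta^{1/2},\qquad \varrho:=\beta^{3/4}.$$
Note that $h\sigma^{-q}=\sigma$ and $\beta^{O(h)}\to1$.

## 2. Truncating the weights on every scale

Put $\zeta=1+\omega$, so that $w=1-\beta+\beta\zeta$. Independently of the environment, sample:

- a simple random walk $S$, called the *spine*;
- i.i.d. Bernoulli$(\beta)$ marks $m_n$;
- i.i.d. variables $\hat\zeta_n$ with the size-biased law of $\zeta$.

Let $\mathcal S$ be the $\sigma$-field they generate, and let $P,E$ refer to the joint law of all variables.

The tilted environment $\tilde w$ is obtained by replacing $w_{n,S_n}$ with $1-\beta+\beta\hat\zeta_n$ whenever $m_n=1$. Then $X_n:=\tilde w_{n,S_n}$ has the size-biased law of $w$. So, if $f$ depends only on times up to $N$,
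$$E f(\tilde w,S)=\mathbb E\mathbf E\Big[f(w,S)\prod_{n\le N}w_{n,S_n}\Big].\tag{2.1}$$

Let $Z^\circ(s,x;t,x')$ be the point-to-point partition function, with weights collected at times in the open interval $(s,t)$. Let $\Lambda^\circ(s,t)$ be $Z^\circ(s,S_s;t,S_t)$ evaluated in the environment $\tilde w$. Define
$$\mathcal K(s,t)=p_{t-s}(S_t-S_s),\qquad \xi_n=\beta(1+\hat\zeta_n)m_n,$$
$$Q^\circ(s,t)=\sum_{k\ge1}\ \sum_{s=t_0<\dots<t_k=t}\ \prod_{i=1}^k\mathcal K(t_{i-1},t_i)\prod_{i=1}^{k-1}\xi_{t_i},\qquad Q_N=\sum_{t=1}^NQ^\circ(0,t)\xi_t .$$
Since $E[X_n|\mathcal S]\le1+\xi_n$, expanding over contacts with the spine gives
$$E[\Lambda^\circ(s,t)\,|\,\mathcal S]\le Q^\circ(s,t).\tag{2.2}$$
Let $\Lambda^+$ be $\Lambda^\circ$ with each $X_n$ multiplied by $1+\beta$. Let $Q^+$ be $Q^\circ$ with $\xi$ replaced by $\beta+(1+\beta)\xi$. Then (2.2) also holds for $\Lambda^+$ and $Q^+$.

The environments seen from the spine at different times, each taken with its $\xi_n$, are i.i.d. and independent of the increments of $S$. Quantities attached to consecutive time intervals are therefore independent, provided each common endpoint is used only once. The next lemma is proved in the Appendix.

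**Lemma 2.1.**

(i) *$\mathcal K(0,n)\le C_dn^{-d/2}$, and $nE[\mathcal K(0,n)^q]\to\kappa$ as $n\to\infty$.*

(ii) *$E[\mathcal K(0,n)/\Lambda^\circ(0,n)]=1$. For each $c>0$ there is $s=s(c,d)>0$ such that $P(\Lambda^\circ(0,n)<sn^{-d/2})\le c$ for all $n$ and $\beta$. The same bound holds for $\mathcal K$.*

(iii) *$P(\xi>x)=(1+o(1))ax^{1-\alpha}$ uniformly for $x\ge\varrho$, and likewise for $\beta\hat\zeta m$. Moreover $P(\xi>x)\le Cax^{1-\alpha}$ for all $x>0$.*

**Proposition 2.2.** *Let $N=\lfloor e^{\tau/h}\rfloor$ with $\tau<T(\vartheta)$. If $\vartheta>1$, we also allow $\tau=N=\infty$.*

(i) *For each $\eta'>0$, $\sup_{n\le N}P\big(Q^\circ(0,n)>(1+\eta')\mathcal K(0,n)\big)\to0$. The same holds for $Q^+$.*

(ii) *If $\tau<\infty$ and $z>0$, then*
$$\limsup\ \sigma^{-1}E\Big[1\wedge\frac{Q_N}{z\sigma}\Big]\le\frac{\vartheta-y(\tau)}{1-q}\,z^{-q}.$$
*If $\xi$ is replaced by $(1+\eta)\xi$, with $\eta>0$ small, the left side is at most $Cz^{-q}$.*

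*Proof.* Fix a small $\eta>0$ and then a large integer $L$. Set $\delta=\log L$, $\ell_j=L^j$ and $u=q\log(1/\varrho)$. In Steps 1–4, $\xi$ may be any of the three sequences in the statement.

**Step 1. (Blocks.)** We define $j$-blocks and kernels $\Gamma_j$ recursively. A $j$-block $B$ occupies an interval $[s_B,t_B]$. It has a weight $W(B)$ and a majorant $\hat W(B)$, both determined by the variables of that interval. We call $B$ *large* if $\hat W(B)>\varrho\,\ell_j^{d/2}$, and *small* otherwise. A *link* is the gap between consecutive blocks, or between a block and an endpoint.

The $0$-blocks are the single sites, with $W=\hat W=\xi$, and $\Gamma_0=\mathcal K$.

Let $\Gamma_{j+1}(s,t)$ be $\Gamma_j(s,t)$ plus a sum over all nonempty sequences of small $j$-blocks in $(s,t)$ whose links all have length at least $\ell_j$. Each sequence contributes the product of its weights $W$ and of $\Gamma_j$ over its links.

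A $(j+1)$-block is a nonempty sequence of large $j$-blocks with links of length in $[\ell_j,\ell_{j+1})$. Its weight is $\prod W\prod\Gamma_{j+1}$. Its majorant is $\prod\hat W\prod\hat\Gamma$, where, for a link of length $n$,
$$\hat\Gamma=e^{n/\ell_{j+1}}\big(\Gamma_{j+1}+n^{-d/2}/L\big).$$
By induction, every $j$-block satisfies
$$\hat W(B)\ge W(B)\,e^{(t_B-s_B)/\ell_j}.\tag{2.3}$$

To treat $Q_N$ we also allow a free endpoint $\partial$. We set $\Gamma_0(t,\partial)=1$ and use the same recursion, with blocks confined to $(t,N]$ and no constraint on the last link.

Define a measure $\nu_j$ on $\mathbb R$ and a number $\mu_j$ by
$$\nu_j(\cdot)=\ell_j\,E\,\#\{j\text{-blocks }B:\ s_B=1,\ q\log\hat W(B)-\log\ell_j\in\cdot\},\qquad \mu_j=\int_{(-\infty,-u]}e^{v/q}\nu_j(dv).$$
By stationarity, fixing $t_B$ instead of $s_B$ gives the same measure. Large blocks correspond to $v>-u$.

**Step 2. (The bulk.)** We claim that if $\sum_{i<j}\mu_i$ is below a constant depending only on $d$, then
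$$E[\Gamma_j(0,n)-\mathcal K(0,n)]\le C_d\,n^{-d/2}\sum_{i<j}\mu_i,\qquad E[\Gamma_j(t,\partial)-1]\le C_d\sum_{i<j}\mu_i.\tag{2.4}$$

Let $\ell=\ell_j$ and $k(n)=n^{-d/2}1_{n\ge\ell}$. Let $D(m)$ be the expected total weight of the small $j$-blocks on $[1,1+m]$. By (2.3),
$$\sum_mD(m)e^{m/\ell}\le\mu_j\ell^{d/2-1},\qquad\text{while}\qquad \sum_nk(n)\le C_d\ell^{1-d/2}.$$
In the convolution $k*D*k(n)$, one of the three lengths is at least $n/3$. If it is an outer one, the contribution is at most $C_d\mu_jk(n)$. If it is the middle one, the contribution is at most $C_d\mu_j\ell^{-d/2}e^{-n/3\ell}1_{n\ge\ell}$. Hence $k*D*k\le C_d\mu_jk$.

Consequently, if $E\Gamma_j(0,n)\le An^{-d/2}$ for all $n$, then
$$E[\Gamma_{j+1}-\Gamma_j](0,n)\le An^{-d/2}\sum_{r\ge1}(C_dA\mu_j)^r.$$
The first bound in (2.4) follows by induction. The second follows in the same way from $\sum k\cdot\sum D\le C_d\mu_j$.

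**Step 3. (The links.)** Let
$$\lambda_j(\cdot)=\ell_j^{-1}\sum_{\ell_j\le n<\ell_{j+1}}P\big(q\log\hat\Gamma(0,n)+\log\ell_j\in\cdot\big).$$
This measure is supported in $[-2\delta,\infty)$. We claim that, for $L$ large,
$$M_j(\gamma):=\int e^{\gamma z}\lambda_j(dz)\le(1+\eta)\kappa\delta\tag{2.5}$$
whenever $|\gamma-1|$ and $\sum_{i\le j}\mu_i$ are small enough in terms of $L$.

Indeed, $x\mapsto x^{q\gamma}$ is subadditive and concave. Jensen's inequality and (2.4) show that the contribution of $\Gamma_{j+1}-\mathcal K$ is small. Since $\ell_j^{d/2}\mathcal K(0,n)$ is bounded, we may replace $\gamma$ by $1$ in the other terms, with an error that is small uniformly in $j$. What remains is
$$\sum_{\ell_j\le n<\ell_{j+1}}e^{n/\ell_{j+1}}\big(E\mathcal K(0,n)^q+L^{-q}/n\big).$$
By Lemma 2.1(i), this is $(1+o(1))\kappa\delta$ as $L\to\infty$, uniformly in $j$.

**Step 4. (The excess.)** We prove by induction that
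$$\nu_j((t,\infty))\le\varepsilon_je^{-(1+\theta_j)t}\quad(t\ge-u),\qquad \mu_{j+1}\le C\varepsilon_j\varrho^{1-q}.\tag{2.6}$$
Here $(\varepsilon_j,\theta_j)$ is a sequence as in Lemma 1.4, with $\varepsilon_0=(1+\eta)a$ and $\kappa'=(1+\eta)^3\kappa$. The index runs up to the first $J$ with $\ell_J>N$.

For small $\eta$, Lemma 1.4 gives $\theta_j=O(h)$, $\varepsilon_j=O(h^2)$ and $\sum_{j\le J}\varepsilon_j=O(h)$. Lemma 2.1(iii) gives the tail bound at $j=0$. It also gives $\mu_0\le Ca\varrho^{1-q}$, except in the case of $Q^+$, where $\mu_0\le C\beta$. So Steps 2 and 3 apply throughout the induction.

Let $\nu_j^+$ be the restriction of $\nu_j$ to $(-u,\infty)$. By independence,
$$\nu_{j+1}((t,\infty))=L\sum_{i\ge0}(\nu_j^+)^{*(i+1)}*\lambda_j^{*i}\,((t+\delta,\infty)).$$
Write $\varepsilon=\varepsilon_j$ and $\gamma=1+\theta_j$. The tails of $\nu_j^+$ are dominated by those of an exponential law of rate $\gamma$ on $(-u,\infty)$, multiplied by $\varepsilon e^{\gamma u}$. The formula for Gamma tails, together with $\sum_{r\le i}x^r/r!\le(x+i)^i/i!$, gives
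$$(\nu_j^+)^{*(i+1)}((x,\infty))\le\varepsilon^{i+1}e^{-\gamma x}\,\frac{\big(\gamma(x+(i+1)u)_++i\big)^i}{i!}.$$
Put $A=\gamma(t+\delta+u)_+$ and $A'=1+\gamma(u+2\delta)$. Integrating over the links,
$$\nu_{j+1}((t,\infty))\le L\varepsilon e^{-\gamma(t+\delta)}\sum_{i\ge0}\frac{(\varepsilon M_j(\gamma))^i(A+iA')^i}{i!}.$$
For $i\ge1$ we have $(A+iA')^i\le((1+\eta)A)^i+((1+\eta^{-1})iA')^i$ and $i^i\le e^ii!$. Using (2.5), we get
$$\nu_{j+1}((t,\infty))\le\varepsilon e^{-\theta_j\delta}(1+C\varepsilon u)\,e^{-\gamma t}\exp\big(\kappa'\delta\varepsilon\,(t+\delta+u)_+\big).$$
For $t\ge-u$ this is the tail bound at level $j+1$. For $t\le-u$ the right side is at most $C\varepsilon e^{-\gamma t}$. Integrating this against $q^{-1}e^{t/q}dt$ gives the bound on $\mu_{j+1}$. This proves (2.6).

In particular,
$$\Pi:=L\sum_{j<J}\nu_j((-u,\infty))\le Ch\varrho^{-q},\qquad\text{so that}\quad \Pi^2=o(\sigma).\tag{2.7}$$

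**Step 5. (Proof of (i).)** Let $R_j$ be the sum, over possibly empty sequences of $j$-blocks in $(0,n)$ with all links of length at least $\ell_j$, of $\prod W\prod\Gamma_j$. Then $R_0=Q^\circ(0,n)$.

Consider the event that, for every $j<J$, no large $j$-block starts in $(0,\ell_{j+1})$ or ends in $(n-\ell_{j+1},n)$. Its probability is at least $1-2\Pi$.

On this event, first sum over the small blocks between consecutive large ones. Then group together large blocks separated by less than $\ell_{j+1}$. This gives $R_j=R_{j+1}$ if $\ell_{j+1}\le n$, and $R_j=\Gamma_{j+1}(0,n)$ if $\ell_j\le n<\ell_{j+1}$. Now (i) follows from (2.4), Markov's inequality and Lemma 2.1(ii).

**Step 6. (Proof of (ii).)** Define $R_j$ in the same way with the free endpoint, so that $R_0=1+Q_N$ and $R_J=\Gamma_J(0,\partial)$. The same regrouping gives $R_j=R_{j+1}+\Delta_j$. Here $\Delta_j\ge0$ collects the sequences whose first large block starts before $\ell_{j+1}$. Thus
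$$Q_N=\big(\Gamma_J(0,\partial)-1\big)+\sum_{j<J}\Delta_j.$$
The first term has mean $O(h\varrho^{1-q})=o(\sigma^2)$. All the $\Delta_j$ vanish with probability at least $1-\Pi$. In particular, $P(Q_N>\eta)\le Ch\varrho^{-q}$.

The inequality $R_j\le R_0$ holds from any starting time. Therefore
$$\Delta_j\le\sum_B\Gamma_{j+1}(0,s_B)\,W(B)\,(1+Q^{(t_B)}),$$
where $B$ ranges over the large $j$-blocks with $\ell_j\le s_B<\ell_{j+1}$. The variable $Q^{(t)}$ is the analogue of $Q_N$ started at time $t$. It is independent of the past and stochastically smaller than $Q_N$.

Let $x=z\sigma$ and $\gamma_j=1+\theta_j$. By (2.6), the expected number of these blocks with $\hat\Gamma(0,s_B)\hat W(B)>s$ is at most $\varepsilon_jM_j(\gamma_j)s^{-q\gamma_j}$. Subadditivity of $1\wedge\cdot$ then gives
$$\sum_jE\Big[1\wedge\frac{\Delta_j}x\Big]\le\sum_j\frac{\varepsilon_jM_j(\gamma_j)}{1-q\gamma_j}\Big(\frac{1+\eta}x\Big)^{q\gamma_j}+\Pi\,P(Q_N>\eta).$$
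The last term is $o(\sigma)$, as in (2.7). Moreover, $\sum_j\varepsilon_jM_j(\gamma_j)\le\theta_0-\theta_J$. Lemma 1.4 now gives the bound $Cz^{-q}$. For the original $\xi$, we let $\eta\to0$ and use the continuity of the solution of (1.1) in $b(0)$. ∎

**Corollary 2.3.** *In the setting of Proposition 2.2, $\Lambda^\circ(0,n)/\mathcal K(0,n)\to1$ in probability, uniformly in $n\le N$. Moreover,*
$$\sup_{n\le N}\sum_x\mathbb E\,|Z^\circ(0,0;n,x)-p_n(x)|\to0 .$$

*Proof.* Let $V=\Lambda^\circ/\mathcal K$ and $\mathcal G=\{Q^\circ\le(1+\eta')\mathcal K\}$. By (2.2) and the identity $E[1/V]=1$,
$$E[V+V^{-1}-2;\ \mathcal G]\le\eta'+P(\mathcal G^c).$$
This proves the first claim. By (2.1), the sum in the second claim equals $2E(1-1/V)_+$. ∎

## 3. Merging large weights

Set $\Lambda[s,s]=X_s$ and $\Lambda[s,t]=X_s\Lambda^\circ(s,t)X_t$. Define $Q[s,t]$ in the same way with $\xi$ in place of $X$. For $\Phi\in\{\Lambda,Q\}$ and $s\le t<s'\le t'$,
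$$\Phi[s,t']\ge\Phi[s,t]\,\Phi^\circ(t,s')\,\Phi[s',t'].\tag{3.1}$$
For a box $I$ of $\ell$ consecutive times, let
$$v(I)=q\log\max_{s\le t,\ s,t\in I}\Phi[s,t]-\log\ell,\qquad f_\ell(t)=P(v(I)\ge t).$$
We call $(\ell,\varepsilon,\theta,H)$ *admissible* if $f_\ell(t)\ge\varepsilon e^{-(1+\theta)t}$ for $0\le t\le H$.

We will use the following observation repeatedly. Suppose that a box reaches a prescribed level. Among the intervals that witness this, choose one with the smallest right endpoint. This endpoint is a stopping time, so the variables after it are fresh. Likewise, the variables before the largest left endpoint are fresh.

**Lemma 3.1.** *In each of the two cases below, there are constants $L=e^\delta\in\mathbb N$, $C$ and $c_0>0$ with the following property. If $(\ell,\varepsilon,\theta,H)$ is admissible, $H\ge\delta$ and $|\theta|+\varepsilon(1+H)\le c_0$, then*
$$\big(L\ell,\ \varepsilon e^{-\theta\delta}(1-C\varepsilon),\ \theta-\kappa'\delta\varepsilon,\ H-\delta\big)$$
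*is admissible.*

(i) *$\Phi\in\{\Lambda,Q\}$; $\kappa'$ is any number in $(0,\kappa)$; $L\ell\le e^{\tau/h}$ for a fixed $\tau<T(\vartheta)$; and $\beta$ is small.*

(ii) *$\Phi=\Lambda$; $\ell$ and $\beta$ are arbitrary; and $\kappa'=\kappa_*>0$. Here all constants depend only on $d$.*

*Proof.* We begin with (i). Fix a small $\eta>0$. The remaining parameters are chosen in the order $R,c,D_0,L,c_0$.

Write $\gamma=1+\theta$ and $\bar f(s)=\varepsilon e^{-\gamma s}$. Take consecutive boxes $I_1,\dots,I_L$ of length $\ell$, and independent uniform variables $U_1,\dots,U_L$. The events
$$\mathcal E_{i,s}=\{v(I_i)\ge s,\ U_i\le\bar f(s)/f_\ell(s)\},\qquad 0\le s\le H,$$
have probability exactly $\bar f(s)$. Fix $t\in[\delta,H]$. We bound $f_{L\ell}(t-\delta)$ from below, using single boxes and pairs of boxes.

*Connections.* Consider $i<i'$ with $D=i'-i\ge D_0$. Let $n$ and $x$ be the duration and the displacement of the spine from the last site of $I_i$ to the first site of $I_{i'}$. Put
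$$G=(1-\eta)\,p_n(x)\,1_{|x|\le R\sqrt n},\qquad g=-\log(\ell G^q).$$
These variables are independent of the two boxes.

By the local limit theorem, for $R$ and then $D_0$ large, we have $Ee^{-g}\ge(1-C_d\eta)\kappa/D$. When $G>0$ we also have $|g-\log D|\le C_R$ and $g\ge0$. Furthermore, given $c>0$, for $D_0$ large and $\beta$ small,
$$P(\Phi^\circ(r,r')<G)\le c\qquad\text{for all } r\in I_i,\ r'\in I_{i'}.\tag{3.2}$$
Indeed, $\Phi^\circ\ge(1-\eta/2)\mathcal K$ with high probability, by Corollary 2.3 or because $Q^\circ\ge\mathcal K$. The additional displacement inside the two boxes is of order $\sqrt\ell$. So the local limit theorem gives $(1-\eta/2)\mathcal K(r,r')\ge G$ with probability tending to one as $D_0\to\infty$.

*Pairs.* For $s\in\eta\mathbb Z\cap[g+\eta,t]$, let $s'$ be the least point of $\eta\mathbb Z$ with $s+s'\ge t+g$. Then $s'\in[0,t]$. Let
$$\mathcal B_{ii'}=\bigcup_s\mathcal E_{i,s}\cap\mathcal E_{i',s'}.$$
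Condition on $G$. As $s$ increases, $\bar f(s)$ decreases and $\bar f(s')$ increases geometrically.

Condition also on the data of $I_{i'}$, and keep only the least $s$ for which $\mathcal E_{i',s'}$ occurs. This least index is at most $s$ with probability at least $\bar f(s')$. Summation by parts gives
$$P(\mathcal B_{ii'}\,|\,G)\ge(1-e^{-\gamma\eta})\sum_s\bar f(s)\bar f(s')\ge(1-C_d\eta)\,\varepsilon\bar f(t)\,e^{-\gamma g}(t-g-2\eta)_+ .$$
For $c_0$ small in terms of $L$, it follows that
$$P(\mathcal B_{ii'})\ge(1-C_d\eta)\frac\kappa D\,\varepsilon\bar f(t)\,(t-\delta-C).\tag{3.3}$$

On $\mathcal E_{i,s}\cap\mathcal E_{i',s'}$, take the smallest right endpoint $r$ in $I_i$ for level $s$, and the largest left endpoint $r'$ in $I_{i'}$ for level $s'$. By (3.1), the union of the $L$ boxes reaches level $s+s'-g-\delta\ge t-\delta$, unless $\Phi^\circ(r,r')<G$.

For fixed $s,s'$, this failure has probability at most $c\bar f(s)\bar f(s')$, by (3.2) and freshness. There are at most $1+t/\eta$ values of $s$. As $G$ varies, $s+s'$ takes at most $2+2C_R/\eta$ values, each at least $t+\log D-C_R$. So, for $c$ small in terms of $R$ and $\eta$, the total failure probability for the pair is at most
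$$\eta(1+t)\,\varepsilon\bar f(t)/D.\tag{3.4}$$

*Overlaps.* We apply Bonferroni's inequality to the events $\mathcal E_{i,t}$ and $\mathcal B_{ii'}$. Each of them is contained in an event that depends only on its own one or two boxes and has probability at most $C\bar f(t)$. For pairs, this uses $\varepsilon(1+t)\le c_0$.

Given two distinct events of the family, one involves a box $I_k$ that the other does not. It forces $\mathcal E_{k,t}\cup\bigcup_{s\in\eta\mathbb Z\cap[0,t]}\mathcal E_{k,s}$, which has probability at most $C\varepsilon$. Each intersection therefore has probability at most $C\varepsilon\bar f(t)$.

For $L$ large, the sum of $1/D$ over the pairs lies between $(1-\eta)L\delta$ and $L\delta$. Combining this with (3.3) and (3.4),
$$f_{L\ell}(t-\delta)\ge L\bar f(t)\big[1+(1-C_d\eta)\kappa\delta\varepsilon(t-\delta)-C\varepsilon\big].$$
Now $L\bar f(t)=\varepsilon e^{-\theta\delta}e^{-\gamma(t-\delta)}$, and $1+x\ge e^{(1-\eta)x}$ for $0\le x\le\eta$. Taking $\eta$ and then $c_0$ small proves (i).

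For (ii), fix a small $\eta=\eta(d)$ and take $c=\eta^2$. Use the deterministic connection $G=c_1(D\ell)^{-d/2}$, where $c_1=c_1(d)\in(0,1)$ is chosen from Lemma 2.1(ii) so that (3.2) holds.

Then $e^{-g}=c_1^q/D$, and $s+s'$ takes a single value. So (3.3) holds with $c_1^q$ in place of $\kappa$. The failure probability is at most $C_dc_1^q$ times the bound (3.4). The rest of the argument is unchanged. ∎

**Corollary 3.2.** *Let $\tau<T(\vartheta)$, $K>0$ and $\eta\in(0,1)$, and let $\Phi\in\{\Lambda,Q\}$. There are $L=e^\delta$ and a sequence as in Lemma 1.4, with $\kappa'=(1-\eta)\kappa$ and $\varepsilon_0=(1-\eta)a$, such that for small $\beta$ the quadruple $(L^j,\varepsilon_j,\theta_j,K/h)$ is admissible whenever $L^j\le e^{\tau/h}$.*

*Proof.* Both $X$ and $\xi$ dominate $\beta\hat\zeta m$. Hence $(1,\varepsilon_0,\theta_0,(\tau+K)/h)$ is admissible by Lemma 2.1(iii). Iterate Lemma 3.1(i); its smallness condition holds by Lemma 1.4. ∎

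**Proposition 3.3.** *If $\tau>T(\vartheta)$, then for small $\beta$ there is $N_0\le e^{\tau/h}$ such that $\mathbb E Z_{kN_0}^{1/2}\le2^{-k}$ for all $k\ge1$.*

*Proof.* Take $\Phi=\Lambda$. By Lemma 2.1(ii), there is $t_0=t_0(d)\ge1$ such that
$$P\big(q\log\Lambda^\circ(0,n)<-\log n-(t_0-6)\big)\le1/10\qquad\text{for all }n.\tag{3.5}$$

**Step 1. (Passing the blow-up time.)** Let $L,\delta,\kappa_*$ be as in Lemma 3.1(ii), and put $c=\delta\min(\kappa_*,1/4)$. Decreasing $\varepsilon$ or increasing $\theta$ preserves admissibility. So there is $c'=c'(d)>0$ such that, for $K$ large and $0<z\le z_*:=c'/K$,
$$(\ell,z^2,-z,K/z)\ \text{admissible}\ \Longrightarrow\ (L\ell,\tilde z^2,-\tilde z,K/\tilde z)\ \text{admissible},\qquad \tilde z=z(1+cz).$$
Here we used $\tilde z^2\le z^2e^{z\delta}(1-Cz^2)$ and $K/\tilde z\le K/z-\delta$. Fix $K$ so large that, in addition, $z_*^2e^K\ge4e^{t_0}$ and $K/(2z_*)\ge t_0$.

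Let $M\ge1$. As time increases to $T(\vartheta)$, we have $y\to-\infty$ and $b\to\infty$. Corollary 3.2, with $\eta$ small, therefore gives $\ell\le e^{T(\vartheta)/h}$ such that $(\ell,z^2,-z,K/z)$ is admissible with $z=Mh$.

Since $1/\tilde z\le1/z-c/2$, after at most $2/(cMh)$ iterations we reach $z\in[z_*,2z_*]$. At the resulting scale $\ell'$, and with $H=K/z$, we have $f_{\ell'}(H)\ge z^2e^Ke^{-H}\ge4e^{t_0-H}$.

Now join $\lfloor e^{H-t_0}\rfloor$ independent boxes. With probability at least $1-e^{-2}$, one of them reaches level $H$. We have found a scale $\ell$ with
$$f_\ell(t_0)\ge\tfrac12,\qquad \ell\le C_d\exp\big((T(\vartheta)+C_d/M)/h\big).\tag{3.6}$$

**Step 2. (Growth.)** Suppose that $f_\ell(t)\ge1/2$. Each half of a box of length $8\ell$ contains an interval of weight at least $(\ell e^t)^{1/q}$ with probability at least $15/16$. Join two such intervals at stopping times, using (3.1) and (3.5). This gives
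$$f_{8\ell}(2t-t_0+1)\ge\big(\tfrac{15}{16}\big)^2\tfrac9{10}\ge\tfrac12 .$$
Iterating from (3.6), we obtain $f_{8^j\ell}(2^j)\ge1/2$ for all $j$.

**Step 3. (Fractional moment.)** Let $n=8^j\ell$ and $N_0=n\lceil C_d\log n\rceil$. Let $\mathcal A$ be the event that some point-to-point partition function is at least $e^{2^j}$, where endpoint weights are included, times lie in $[1,N_0]$, and the starting point lies in $[-N_0,N_0]^d$.

Markov's inequality gives $\mathbb P(\mathcal A)\le N_0^2(2N_0+1)^de^{-2^j}$. By (2.1), Step 2 and independence along the spine, $\mathbb E[Z_{N_0};\mathcal A^c]\le2^{-N_0/n}$.

Write $Z_{N_0}(x)$ for the contribution of the paths ending at $x$. By the Cauchy–Schwarz inequality,
$$\sum_x\mathbb EZ_{N_0}(x)^{1/2}\le(2N_0+1)^{d/2}\Big(\mathbb P(\mathcal A)^{1/2}+\mathbb E[Z_{N_0};\mathcal A^c]^{1/2}\Big).$$
The right side is at most $1/2$ for a suitable $j\le\log_2\log(2\ell)+C_d$. For this $j$ we have $N_0\le C_d\ell(\log2\ell)^4$, which is at most $e^{\tau/h}$ if $M$ is large.

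Finally, decompose paths according to their positions at multiples of $N_0$ and use subadditivity of the square root. This gives $\mathbb EZ_{kN_0}^{1/2}\le2^{-k}$. ∎

## 4. Proof of Theorem 1.1

If $\tau>T(\vartheta)$, apply Proposition 3.3 with some $\tau'\in(T(\vartheta),\tau)$. Since $Z_n^{1/2}$ is a supermartingale, we get $\mathbb EZ_N^{1/2}\to0$.

From now on $\tau<T(\vartheta)$, and we write $\Theta=\vartheta-y(\tau)$.

**Lemma 4.1.** *The function $z\mapsto\sigma^{-1}P(Q_N>z\sigma)$ converges to $\Theta z^{-q}$, pointwise on $(0,\infty)$ and in $L^1(0,z_0)$ for every $z_0$.*

*Proof.* Proposition 2.2(ii) gives the sharp upper bound for the integral over $(0,z_0)$. By Scheffé's argument and monotonicity in $z$, it suffices to prove the pointwise lower bound.

Apply Corollary 3.2 to $\Phi=Q$, and let $J_0=\lceil\delta^{-1}\log(1/\beta)\rceil$. Consider the disjoint boxes
$$I=(D\ell,(D+1)\ell],\qquad \ell=L^j,\qquad L^{J_0}\le D<L^{J_0+1},\qquad L^{j+J_0+1}\le N.$$
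For each of them put
$$G_I=(1-\eta)\mathcal K(0,D\ell)\,1_{|S_{D\ell}|\le R\sqrt{D\ell}},\qquad t_I=q\log(z\sigma/G_I)-\log\ell .$$
When $G_I>0$, we have $t_I=\log D+q\log\sigma+O(1)$, which lies in $[0,C\log(1/\beta)]$.

Thinning as in Lemma 3.1, we obtain events $\mathcal A_I\subset\{G_I>0,\ v(I)\ge t_I\}$. Their probabilities, conditional on the variables up to time $D\ell$, are
$$\varepsilon_je^{-(1+\theta_j)t_I}=(1+o(1))\,\varepsilon_j\,\ell\,G_I^q\,(z\sigma)^{-q}.$$
These are at most $C\varepsilon_j\sigma^{-q}/D$, and the sum of these bounds over all boxes is $O(\sigma)$. Hence the probabilities of the pairwise intersections sum to $O(\sigma^2)$.

Since $J_0=o(1/h)$, Lemma 1.4 gives, for $R$ large,
$$\sum_IP(\mathcal A_I)\ge(1-C_d\eta)(z\sigma)^{-q}\sum_j\kappa\delta\varepsilon_j\ge\big(\Theta-o_\eta(1)\big)z^{-q}\sigma ,$$
where $o_\eta(1)\to0$ as $\eta\to0$.

On $\mathcal A_I$, let $r$ be the largest left endpoint for level $t_I$. Then $Q_N\ge z\sigma$, provided that $\mathcal K(0,r)\ge G_I$. The increments in $(D\ell,r]$ are fresh and $D\to\infty$. So, by the local limit theorem, this condition holds with conditional probability $1-o(1)$. Bonferroni's inequality and $\eta\to0$ finish the proof. ∎

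Let $\tilde Z_N$ be the partition function in the tilted environment, and put $Y=\tilde Z_N-Z_N$.

**Lemma 4.2.** $E[1\wedge(|Y-Q_N|/\sigma)]=o(\sigma)$.

*Proof.* Expanding over contacts gives $Y=\sum_AY_A$ and $Q_N=\sum_AQ_A$, where $A$ ranges over the nonempty subsets of $[1,N]$. For $|A|=k$, the term $Y_A$ is a product of $2k+1$ factors, which are independent given $\mathcal S$:

- $k$ links $Z^\circ$ between consecutive spine points of $\{0\}\cup A$, in the original environment;
- $k$ site factors $\beta(\hat\zeta_n-\zeta_{n,S_n})m_n$;
- a point-to-line partition function from the last point of $A$ to time $N$.

In $Q_A$, these factors are replaced by $\mathcal K$, $\xi_n$ and $1$ respectively. Each replacement bounds the conditional mean of the absolute value of the original factor.

*Large sets.* Let $Q_N^{(\eta)}$ be $Q_N$ with $\xi$ replaced by $(1+\eta)\xi$. The conditional mean of $\sum_{|A|>k}|Y_A-Q_A|$ is at most $2(1+\eta)^{-k}Q_N^{(\eta)}$. By Jensen's inequality and Proposition 2.2(ii), these sets contribute at most $C(1+\eta)^{-qk}\sigma$. So it suffices to treat each fixed $k$.

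*Sets of size $k$.* By telescoping, $E[|Y_A-Q_A|\,|\,\mathcal S]$ is at most a sum of $2k+1$ terms. Each term is $Q_A$ with one of the following changes:

(a) one link $\mathcal K$ is multiplied by $e=E[\,|Z^\circ/\mathcal K-1|\ |\,\mathcal S]$;

(b) one $\xi_n$ is replaced by $2\beta m_n$;

(c) the product is multiplied by $\sup_{n\le N}\mathbb E|Z_n-1|$.

By Corollary 2.3, applied with a slightly larger $\tau$, both $E[e]$ and the factor in (c) tend to zero uniformly.

Let $\gamma=(\alpha-1)(1-h)=q+O(h)$. Lemma 2.1 gives, for all $x>0$,
$$E[1\wedge x\xi]\le(Cax^{\alpha-1})^{1-h}\le Cax^\gamma,\qquad E\xi^\gamma\le Ca/h,\qquad \sum_{n\le N}E\mathcal K(0,n)^\gamma\le C/h .$$
Apply the first bound to one site and the second to the other sites. This gives
$$\sum_{|A|=k}E\Big[1\wedge\frac{Q_A}\sigma\Big]\le C^k\,a\,(a/h)^{k-1}h^{-k}\sigma^{-\gamma}\le C^k\sigma .$$

In this computation, changes (a) and (c) gain a factor $o(1)$. For (a) this follows from $E(\mathcal Ke)^\gamma\le Cn^{-1}(Ee)^\gamma$, where $n\le N$ is the length of the link.

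For $k\ge2$, change (b) gains a factor $O(h)$. Indeed, $E(2\beta m)^\gamma\le Ca$, and the first bound can be applied at another site. For $k=1$, change (b) contributes at most $C\beta^2/\sigma=o(\sigma)$.

Subadditivity and concavity of $1\wedge\cdot$ complete the proof. ∎

*Proof of Theorem 1.1.* Let $\varphi(t)=\mathbb Ee^{it(Z_N-1)/\sigma}$. By (2.1),
$$\varphi'(t)=\frac i\sigma E\Big[e^{it(Z_N-1)/\sigma}\big(e^{itY/\sigma}-1\big)\Big].$$
Lemma 4.2 allows us to replace $Y$ by $Q_N$, which is independent of $Z_N$. Lemma 4.1 then gives, uniformly for bounded $t$,
$$\varphi'(t)=\varphi(t)\cdot i\Theta q\int_0^\infty(e^{itz}-1)z^{-1-q}dz+o(1).$$
By Gronwall's lemma, $(Z_N-1)/\sigma$ converges in law to $\Theta^{1/\alpha_c}\mathcal X$. Since $\sigma\to0$, so does $\sigma^{-1}\log Z_N$. ∎

## 5. Proof of Theorems 1.2 and 1.3

*Proof of Theorem 1.2.* Proposition 3.3 and Jensen's inequality give $F\le-2\log2/N_0$. Hence $\liminf h\log|F|\ge-T(\vartheta)$.

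For the converse, let $n=\lfloor e^{\tau/h}\rfloor$ with $\tau<T(\vartheta)$. Let $\pi_x(t,x')$ be the probability of visiting $(t,x')$ under the polymer measure associated with $Z^\circ(x):=Z^\circ(0,0;n,x)$. Call a path $S$ with $S_n=x$ *good* for a given environment if
$$p_n(x)\ge n^{-d},\qquad \tfrac12p_n(x)\le Z^\circ(x)\le2p_n(x),\qquad \sum_{0<t<n}\pi_x(t,S_t)\le16/\beta .$$

The spine is good for $\tilde w$ with probability at least $1/2$. Indeed, the first two conditions hold with high probability by Lemma 2.1(ii) and Corollary 2.3. For the third, note that
$$\Lambda^+(0,n)\ge\beta\,\Lambda^\circ(0,n)\sum_t\pi_{S_n}(t,S_t).$$
Also, $\Lambda^+\le8\mathcal K$ with probability at least $7/8-o(1)$, by (2.2) and Proposition 2.2(i).

Let $Z^{\rm g}(x)\le2p_n(x)$ be the contribution of good paths to $Z^\circ(x)$. By (2.1), $\sum_x\mathbb EZ^{\rm g}(x)\ge1/2$. So for some $x$ we have $\mathbb P(Z^{\rm g}(x)\ge p_n(x)/4)\ge1/8$.

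Intersect this event with the event that all weights reachable before time $n$ are at most $16n(2n+1)^d$. We obtain an event $\mathcal A$ of probability at least $1/16$. On $\mathcal A$, the polymer measure restricted to good paths ending at $x$ has marginals $\pi^{\rm g}\le8\pi_x$. Therefore $\sum_{t,x'}\pi^{\rm g}(t,x')^2\le128/\beta$.

Let $w'\in\mathcal A$ and let $w$ be arbitrary. All weights are at least $1/2$, so Jensen's inequality gives
$$\log Z_{n-1}(w)\ge-C\log n\,\Big(1+\sum_{t,x'}\pi^{\rm g}_{w'}(t,x')\,1_{w_{t,x'}\ne w'_{t,x'}}\Big).$$

We now use Talagrand's convex distance inequality [T95]. For a product measure and any event $\mathcal B$, it states that $\mathbb P(\mathcal B)\,\mathbb P(d_T(\cdot,\mathcal B)\ge s)\le e^{-s^2/4}$, where
$$d_T(w',\mathcal B)=\sup_{c\ge0,\ |c|_2\le1}\ \inf_{w\in\mathcal B}\ \sum_ic_i1_{w_i\ne w_i'}.$$
Take $\mathcal B=\{\log Z_{n-1}<-C\log n\,(1+s\sqrt{128/\beta})\}$. Every point of $\mathcal A$ is at convex distance at least $s$ from $\mathcal B$. Hence $\mathbb P(\mathcal B)\le16e^{-s^2/4}$.

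Integrating in $s$,
$$F\ge\frac{\mathbb E\log Z_{n-1}}{n-1}\ge-\frac{C\log n}{n\sqrt\beta}.$$
Thus $\limsup h\log|F|\le-\tau$. Letting $\tau\uparrow T(\vartheta)$ completes the proof. ∎

*Proof of Theorem 1.3.* For $\vartheta>1$, Corollary 2.3 holds with $N=\infty$. So for small $\beta$ and all $n$,
$$\mathbb E[Z_{n-1}\wedge2]\ge\sum_x\mathbb E[Z^\circ(x)\wedge2p_n(x)]\ge P\big(\Lambda^\circ(0,n)\le2\mathcal K(0,n)\big)\ge\tfrac12 .$$
By bounded convergence, $Z_\infty>0$ with positive probability. Kolmogorov's zero–one law then gives weak disorder.

For a family of laws, fix $\vartheta>0$ and choose $\beta$ so that $h=(\alpha-\alpha_c)/(q\vartheta)$. As $\alpha\downarrow\alpha_c$, weak disorder holds if $\vartheta>1$. If $\vartheta<1$, then $F<0$ by Theorem 1.2. By monotonicity in $\beta$, the value of $h$ at $\beta_c$ is asymptotic to $(\alpha-\alpha_c)/q$. This is the stated formula. ∎

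## Appendix A. Auxiliary estimates

*Proof of Lemma 1.4.* (i) In the variables $\theta_j/h$ and $2\kappa'\varepsilon_j/h^2$, the recursion is the Euler scheme for (1.1) with step $\delta h$. On bounded sets, the additional error per step is $O(h^2\log(1/\beta))=o(h)$. The discrete Gronwall lemma gives the claim.

(ii) Choose $\kappa''>\kappa'$ such that $2\kappa''\varepsilon_0\le\theta_0^2$ for small $\beta$. Suppose that $0<\theta_j\le\theta_0$ and $2\kappa''\varepsilon_j\le\theta_j^2$. Then $0<\theta_{j+1}\le\theta_0$, and
$$\theta_{j+1}^2\ge\theta_j^2\big(1-\delta\theta_j\kappa'/\kappa''\big),\qquad \varepsilon_{j+1}\le\varepsilon_j\big(1-(1-o(1))\delta\theta_j\big).$$
The $o(1)$ is uniform in $j$. So both conditions pass to $j+1$. The bound on $\sum_j\varepsilon_j$ follows by telescoping. ∎

*Proof of Lemma 2.1.* (i) We have $E\mathcal K(0,n)^q=\sum_xp_n(x)^{\alpha_c}$. On the sites of the correct parity, the local limit theorem approximates $p_n$ by twice the Gaussian density $\phi_n$ of covariance $(n/d)\,\mathrm{Id}$. The sum is therefore asymptotic to $2^q\int\phi_n^{\alpha_c}=\kappa/n$. The same theorem gives the uniform bound on $\mathcal K$.

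(ii) By (2.1), $E[\mathcal K/\Lambda^\circ]=\sum_xp_n(x)=1$. Similarly,
$$P(\Lambda^\circ<sn^{-d/2})\le P(|S_n|>R\sqrt n)+\sum_{|x|\le R\sqrt n}sn^{-d/2}\le R^{-2}+(2R+1)^ds .$$
Choose $R$ large and then $s$ small. The case $\beta=0$ gives the bound for $\mathcal K$.

(iii) We have $P(\xi>x)=\beta\,\mathbb E[\zeta;\ \zeta>x/\beta-1]$. By (B), as $x/\beta\to\infty$ this is asymptotic to $c_*\frac\alpha{\alpha-1}\beta^\alpha x^{1-\alpha}$. By (C), $c_*\frac\alpha{\alpha-1}\beta^\alpha\sim a$. The same computation applies to $\beta\hat\zeta m$. When $x/\beta$ is bounded, we use $P(\xi>x)\le\beta$. ∎
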